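# Connected components of the strata of branched projective structures with fixed holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Branched projective structures on a closed surface of genus $g\ge2$ with given holonomy are stratified by the orders of their branch points. Calsamiglia, Deroin and Francaviglia proved that for quasi-Fuchsian holonomy the union of the strata of a given positive degree is connected, and asked for the components in general. We determine the components of every stratum with at least $3g$ branch points, for every irreducible holonomy and arbitrary orders. Such a stratum is connected unless all orders are even, in which case it has one component for each spin structure. The proof adapts the method of Chen and Gendron for $k$-differentials, in which degenerate objects single out components, and combines it with connectedness theorems for ample divisors.

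## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge 2$ and let $\rho\colon\pi_1(S)\to \mathrm{PSL}_2(\mathbb C)$ be a representation. A *branched projective structure* with holonomy $\rho$ is a pair $\sigma=(X,D)$, where $X$ is a Riemann surface marked by $S$ and $D\colon\widetilde X\to\mathbb P^1$ is a non-constant $\rho$-equivariant holomorphic map. The critical points of $D$ define the branch divisor $B(\sigma)$ on $X$. Denote by $\mathcal M_{b,\rho}$ the space of structures with $\deg B(\sigma)=b$.

For a partition $\mu=(n_1,\dots,n_k)$ of $b$, the *stratum* $\mathcal M_\rho(\mu)$ parameterizes structures together with distinct points $p_1,\dots,p_k$ such that $B(\sigma)=\sum n_ip_i$. It is a complex manifold of dimension $k$. Two structures lie in the same component exactly when one is obtained from the other by moving branch points without changing their orders. Thus the components are the leaves of the isomonodromic foliation.

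Existence is well understood. Set $w(\rho)=0$ if $\rho$ lifts to $\mathrm{SL}_2(\mathbb C)$ and $w(\rho)=1$ otherwise. One always has $b\equiv w(\rho)\pmod 2$. Gallo, Kapovich and Marden [GKM] realized every non-elementary $\rho$ with $b=w(\rho)$, and Le Fils [LF] determined which strata are non-empty.

Much less is known about components. Unbranched structures are described by Goldman [Go] for Fuchsian holonomy and by Baba [Ba] for purely loxodromic holonomy. Calsamiglia, Deroin and Francaviglia [CDF] proved that $\mathcal M_{b,\rho}$ is connected when $\rho$ is quasi-Fuchsian and $b>0$ is even. They observed that connectedness can fail for other $\rho$, and raised the problem of determining the components in general [CDF, §1.1]. Their theorem allows branch points to split and merge. As far as we know, the components of the strata with multiple branch points had not been classified in any range, even for Fuchsian holonomy.

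We call $\rho$ *irreducible* if its image fixes no point of $\mathbb P^1$. Every non-elementary representation is irreducible. Our main result solves the problem for all such $\rho$ and all orders, once the number of branch points reaches $3g$.

**Theorem 1.1.** *Let $\rho$ be irreducible and let $\mu=(n_1,\dots,n_k)$ be a tuple of positive integers with $k\ge 3g$ and $\sum n_i\equiv w(\rho)\pmod 2$.*

1. *If some $n_i$ is odd, then $\mathcal M_\rho(\mu)$ is non-empty and connected.*
2. *If all $n_i$ are even, then $\mathcal M_\rho(\mu)$ has exactly $2^{2g}$ connected components. After choosing a lift of $\rho$, they correspond bijectively to the spin structures on $S$.*

The spin invariant is defined in Section 2.3. It is the counterpart of the parity of differentials [KZ, CG] and of covers with odd ramification [Se, Fr]. For the spaces studied in [CDF] we get a slightly better bound.

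**Theorem 1.2.** *If $\rho$ is irreducible, $b\ge 3g-2$ and $b\equiv w(\rho)\pmod 2$, then $\mathcal M_{b,\rho}$ is non-empty and connected.*

A lower bound linear in $g$ is necessary. For $g\geq3$, both theorems fail for suitable $\rho$ with $2g-3$ simple branch points (Remark 6.2). We do not determine the optimal bounds, and we do not treat reducible holonomy or strata with fewer branch points.

Our starting point is the principle used by Chen and Gendron [CG] for $k$-differentials. If a degenerate object lies in the closure of only one component, then components can be compared along the boundary. They deduce this uniqueness from the smoothness of the space of multi-scale differentials. We deduce it from the theorem of Liu and Osserman [LO] on rational functions.

The flat geometry that produces degenerations in [CG] is not available for general holonomy, and we use positivity in its place. We embed the stratum in a reducible space that is proper over Teichmüller space. We show that the extra irreducible components can be attached one at a time along connected sets, so they do not affect $\pi_0$. The same argument shows that adding a branch point of order two does not affect $\pi_0$ either. With enough branch points, the theorem of Fulton and Lazarsfeld [FL] applies.

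### Applications

Suppose $k\ge3g$ and some $n_i$ is odd. By Theorem 1.1, two unmarked structures of type $\mu$ with irreducible holonomy lie on the same isomonodromic leaf if and only if their holonomies agree up to conjugation and a mapping class. The leaves are therefore in bijection with the mapping class group orbits of irreducible characters of the correct parity. For $\rho$ with values in $\mathrm{SO}(3)$, the theorem classifies, up to isomonodromic deformation, the marked spherical metrics with cone angles $2\pi(n_i+1)$ and a given non-coaxial monodromy.

### Organization

Section 2 introduces degenerate structures and the spin invariant. Section 3 studies the operation of breaking up a branch point. Section 4 states the connectedness theorems that we use. Section 5 compares adjacent strata, and Section 6 proves Theorems 1.1 and 1.2.

### Notations

From now on $\rho$ is irreducible. We count developing maps, so the usual space of structures is the quotient of ours by the centralizer of $\rho$. This group is finite, and it is trivial when $\rho$ is non-elementary.

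We write $\mathcal X\to\mathcal T$ for the universal curve over Teichmüller space, so that $\dim\mathcal X=3g-2$. A subscript $X$ denotes the fiber over $X\in\mathcal T$. Complex spaces are reduced, and projective bundles parameterize lines. From Section 2 on, a signature may have zero entries, which stand for unbranched marked points. Its sum is always assumed congruent to $w(\rho)$ modulo $2$. The vectors $e_i$ form the standard basis of $\mathbb Z^k$.

## 2. Degenerate projective structures

In this section we enlarge the strata to spaces that are proper over $\mathcal T$. The description of projective structures as sections of a flat bundle is classical (see [GKM, §11]).

### 2.1. Line subsheaves

Let $\mathcal P\to\mathcal X$ be the flat $\mathbb P^1$-bundle defined by $\rho$. Locally over $\mathcal T$ we write $\mathcal P=\mathbb P(E)$, where $E$ has rank two and $\deg E\equiv w(\rho)\pmod 2$ on each curve. If $\rho$ lifts, we fix a lift and let $E$ be the associated flat bundle, so $\det E$ is trivial. Otherwise we lift $\rho$ away from a local section of $\mathcal X\to\mathcal T$ and extend the flat bundle with residue $\frac12\mathrm{Id}$.

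A local frame of $E$ is *adapted* if the horizontal sections of $\mathcal P$ are constant in it. Two adapted frames differ by a constant matrix times a nowhere vanishing function.

Let $\Lambda$ be a line bundle on $X$ and let $\varphi\neq 0$ be a section of $E\otimes\Lambda$. Write $\varphi=(\varphi_1,\varphi_2)$ in an adapted frame. The Wronskian
$$W(\varphi)=(\varphi_1'\varphi_2-\varphi_1\varphi_2')\,dz$$
is a global section of $K_X\otimes\det E\otimes\Lambda^2$. It is non-zero because $\rho$ is irreducible. The ratio $D=\varphi_1/\varphi_2$ defines a structure $\sigma$. If $A$ is the zero divisor of $\varphi$, then
$$\operatorname{div}W(\varphi)=B(\sigma)+2A. \tag{2.1}$$
Conversely, $(\sigma,A)$ determines $\Lambda$, and determines $\varphi$ up to scale.

Let $\mathcal Q(b)$ be the space of triples $(X,\Lambda,[\varphi])$ for which (2.1) has degree $b$. This is the relative Quot space of the subsheaves $\Lambda^{-1}\subset E$. It is unchanged by twisting $E$, and hence is defined over all of $\mathcal T$. It contains $\mathcal M_{b,\rho}$ as the open set $A=0$.

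We recall its standard presentation. Let $\mathrm{Pic}$ be the relevant component of the Picard variety of $X$, with a Poincaré bundle $\mathcal L$ normalized at a point. Then the restriction $\mathcal L_x$ to $\mathrm{Pic}\times\{x\}$ is numerically trivial for every $x\in X$. For a reduced divisor $Z$ of large degree, the spaces $H^0(E\otimes\Lambda(Z))$ form a vector bundle $V$ on $\mathrm{Pic}$ with
$$\operatorname{rk}V=b+4-4g+2\deg Z. \tag{2.2}$$

The dual $V^*$ is ample. For a line bundle in place of $E$ this is [ACGH, Chapter VII, Proposition 2.2]. Embedding $E$ in a sum of two line bundles reduces the claim to that case.

The fiber $\mathcal Q(b)_X\subset\mathbb P(V)$ is defined by the vanishing of the $2\deg Z$ polar coefficients of $\varphi$. Each of these is a section of an ample line bundle $\mathcal O(1)\otimes\mathcal L_z$ with $z\in Z$. The construction works in families over small open subsets of $\mathcal T$, which gives the following.

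**Lemma 2.1.** *The map $\mathcal Q(b)\to\mathcal T$ is proper. For $x\in X$, the value $\varphi(x)$ is a section of $E_x\otimes H_x$, where $H_x=\mathcal O(1)\otimes\mathcal L_x$ is ample on $\mathcal Q(b)_X$. Locally on $\mathcal X$, these data depend holomorphically on $(X,x)$.*

### 2.2. Prescribing the Wronskian

For $\mu=(n_1,\dots,n_k)$ with sum $b$, define
$$\mathcal U(\mu)=\Big\{(X,\Lambda,[\varphi],p_1,\dots,p_k):\ \operatorname{div}W(\varphi)=\sum n_ip_i\Big\},$$
where the $p_i$ may coincide. This space is proper over $\mathcal T$. If all $n_i$ are positive, it is finite over $\mathcal Q(b)$.

By (2.1), a point of $\mathcal U(\mu)$ is the same as a pair $(\sigma,p)$ such that $\sum n_ip_i-B(\sigma)$ is twice an effective divisor $A$. The stratum $\mathcal M_\rho(\mu)$ is the Zariski open subset where $A=0$ and the $p_i$ are distinct.

Let $\alpha\in\mathbb Z^k$ satisfy $0\le 2\alpha_i\le n_i$ for all $i$. Adding $\sum\alpha_ip_i$ to $A$ identifies $\mathcal U(\mu-2\alpha)$ with the closed analytic subset $A\ge\sum\alpha_ip_i$ of $\mathcal U(\mu)$. This identification does not change $(\sigma,p)$.

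### 2.3. The spin invariant

Suppose all $n_i$ are even. Then $\rho$ lifts, and on $\mathcal U(\mu)$ we have $K_X\otimes\Lambda^2\cong\mathcal O(\sum n_ip_i)$. Therefore
$$\theta=\Lambda^{-1}\Big(\sum \tfrac{n_i}{2}\,p_i\Big)$$
is a theta characteristic. Through the marking it determines a spin structure on $S$.

Let $\Theta(\mu)$ be the set of the $2^{2g}$ spin structures on $S$ if all $n_i$ are even, and a single point otherwise. In both cases we have a locally constant map
$$\theta\colon\mathcal U(\mu)\to\Theta(\mu).$$
It is compatible with the inclusions $\mathcal U(\mu-2\alpha)\subset\mathcal U(\mu)$.

## 3. Breaking up a branch point

In this section we describe the closure of $\mathcal M_\rho(\mu)$ in $\mathcal U(\mu)$ and show that each of its points selects one component of the stratum. For two simple branch points, the relation between collisions and bubbling is studied in [DFT].

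### 3.1. Balanced tuples

A tuple of non-negative integers is *balanced* if its sum is even and no entry exceeds the sum of the others.

**Lemma 3.1.** *Let $s\geq3$. If $(m_1,\dots,m_s)$ is balanced and $c'=\min(m_1+m_2,\ m_3+\dots+m_s)$, then $(c',m_1,m_2)$ and $(c',m_3,\dots,m_s)$ are balanced. Conversely, if these two tuples are balanced for some $c'$, then so is $(m_1,\dots,m_s)$.*

*Proof.* The two sums in the minimum have the same parity, and $c'$ exceeds neither. Consider an entry $m_i$. If $c'$ equals the sum of the group containing $m_i$, the required inequality for $m_i$ is trivial. Otherwise it is the inequality for $m_i$ in the original tuple. The converse follows by combining the two systems of inequalities. ∎

### 3.2. The operation

Let $\mathcal H(c;n_1,\dots,n_r)$ be the space of tuples $(f,q_1,\dots,q_r)$ with the following properties:

- the $q_i$ are distinct points of $\mathbb C$;
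- $f$ is a rational function with $f(z)=z^{c+1}+O(z^c)$ at infinity;
- the branch divisor of the map $f\colon\mathbb C\to\mathbb P^1$ is $\sum n_iq_i$.

Near infinity put $\zeta_f=f^{1/(c+1)}=z+O(1)$. We call $f$ *small* if $\zeta_f^{-1}$ extends univalently to a neighborhood of $\{|\zeta|\ge \frac12\}\cup\{\infty\}$ and the image of this closed disk contains no $q_i$.

The group $\mathbb C^*$ acts by $f_t(z)=t^{c+1}f(z/t)$ and $q_i\mapsto tq_i$. If $f$ is small, so is $f_t$ for $0<|t|\le1$. Every compact family becomes small when $|t|$ is small enough.

Let $x$ be a point of branch order $c\ge0$ of a structure $\sigma$. Choose a disk $\{|\zeta|\le1\}$ centered at $x$ and a Möbius coordinate in which $D=\zeta^{c+1}$. For small $f$, glue
$$X\setminus\{|\zeta|\le\tfrac12\}\qquad\text{to}\qquad\mathbb P^1\setminus\zeta_f^{-1}\big(\{|\zeta|\ge1\}\cup\{\infty\}\big)$$
by $\zeta=\zeta_f(z)$ along the annulus $\frac12<|\zeta|<1$. The maps $D$ and $f$ agree on the overlap. Since a disk is replaced by a disk, we obtain a marked structure with holonomy $\rho$. We say that it is obtained by *inserting* $f$ at $x$. The result depends holomorphically on $f$.

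Write $f=F/G$ with $F$ and $G$ monic and coprime, of degrees $a+c+1$ and $a$. By Riemann–Hurwitz, $2a=\sum n_i-c$. The function $f_t$ is the ratio of the entries of
$$\big(t^{a+c+1}F(z/t),\ t^aG(z/t)\big).$$
This pair extends holomorphically to $t=0$ with value $(z^{a+c+1},z^a)$, and the gluing map $\zeta_{f_t}$ extends by the identity. Hence, as $t\to0$, the new structures converge in the Quot space to $\sigma$ with $a\cdot x$ added to $A$, and the points $tq_i$ converge to $x$.

**Lemma 3.2.** *Let $r\ge1$. The space $\mathcal H(c;n_1,\dots,n_r)$ is non-empty if and only if $(c,n_1,\dots,n_r)$ is balanced. In that case the locus of small functions is non-empty and connected.*

*Proof.* The degree of $f$ is $1+\frac12(c+\sum n_i)$, and no local degree exceeds it. This proves necessity.

For existence, a power map suffices when $r=1$, and also when $r=2$ and an entry vanishes. The remaining case with $r=2$ is [LO, Lemma 2.1]. For $r\ge3$, take $c'$ as in Lemma 3.1 and use induction. Insert a small function of type $(c';n_1,n_2)$ at the first marked point of a function of type $(c;c',n_3,\dots,n_r)$.

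For connectedness we use [LO, Proposition 1.1(c) and Theorem 1.2]. It states that the space of rational functions with labeled distinct ramification points of prescribed orders, and no other ramification, is irreducible. Marking additional unramified points preserves this property.

The group $\mathrm{PGL}_2\times\mathrm{PGL}_2$ acts transitively on the possible choices of one marked point, its image and the leading coefficient there. The stabilizer consists of the pairs $(\lambda z+\beta,\ \lambda^{c+1}w+\gamma)$ and is connected. Hence the slice $\mathcal H$ is connected. Finally, two small functions can be joined by a path in $\mathcal H$. Rescaling this path, and joining its ends to the given functions by rescaling, gives a path of small functions. ∎

### 3.3. Smoothing degenerate structures

For $u=(\sigma,p)\in\mathcal U(\mu)$ and $x\in X$, let $I_x=\{i:p_i=x\}$ and let $c_x$ be the order of $B(\sigma)$ at $x$. Define
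$$\mathcal G(\mu)=\big\{u\in\mathcal U(\mu):\ (c_x,(n_i)_{i\in I_x})\text{ is balanced for every }x\big\}.$$
Note that every point of $\mathcal U(\mu)$ satisfies the parity condition and the inequality $c_x\le\sum_{I_x}n_i$.

**Proposition 3.3.** *The stratum $\mathcal M_\rho(\mu)$ is a complex manifold of dimension $k$, and its closure in $\mathcal U(\mu)$ is $\mathcal G(\mu)$. Each point of $\mathcal G(\mu)$ lies in the closure of exactly one component of $\mathcal M_\rho(\mu)$. Consequently*
$$\pi_0\,\mathcal M_\rho(\mu)=\pi_0\,\mathcal G(\mu),$$
*and every connected component of $\mathcal G(\mu)$ is an irreducible analytic set of dimension $k$.*

*Proof.* Fix $u=(\sigma,p)\in\mathcal U(\mu)$ and choose disjoint disks as above around the points $x\in\{p_1,\dots,p_k\}$. We claim that every $u'=(X',D',p')\in\mathcal M_\rho(\mu)$ close enough to $u$ is obtained from $\sigma$ by inserting small functions $f_x\in\mathcal H(c_x;(n_i)_{i\in I_x})$.

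Let $X_0$ be the complement in $X$ of the disks $\{|\zeta|<\frac14\}$. On this compact set $\varphi$ and $W(\varphi)$ do not vanish. Hence $D$ is a local biholomorphism there, and $D'$ is $C^1$-close to $D$ in a smooth local trivialization of $\mathcal X$.

The inverse function theorem gives a unique embedding $h\colon X_0\to X'$ close to the inclusion whose lift satisfies $D'\circ \tilde h=D$. This embedding is holomorphic. The complement of its image is a union of disks, one for each $x$, containing the points $p_i'$ with $i\in I_x$. Use $h$ to cap off each disk with $\{|\zeta|\ge\frac14\}\cup\{\infty\}$. We get a sphere on which $D'$ and $\zeta^{c_x+1}$ glue to a meromorphic function. In a global coordinate $z=\zeta+O(1)$, this is the required small function. The claim follows.

If $u\in\mathcal M_\rho(\mu)$, the inserted functions are $z^{n_i+1}+v_i$, up to translation of $z$. The values $v_i=D'(p_i')$ are therefore local coordinates, which proves the first assertion.

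If $u$ lies in the closure of the stratum, the claim and Lemma 3.2 show that $u\in\mathcal G(\mu)$. Conversely, suppose $u\in\mathcal G(\mu)$. By Lemma 3.2, the structures obtained by inserting small functions at all the points $x$ form a non-empty connected subset of $\mathcal M_\rho(\mu)$. By rescaling, $u$ lies in its closure. By the claim, this subset contains all points of the stratum near $u$. Thus exactly one component is adjacent to $u$.

Finally, $\mathcal M_\rho(\mu)$ is smooth and Zariski open in $\mathcal U(\mu)$, so the closures of its components are irreducible components of $\mathcal U(\mu)$. They form a locally finite family, and we have just shown that they are disjoint. ∎

The same cut-and-paste argument at a point of $\mathcal M_{b,\rho}$ shows that the nearby structures are those obtained by moving branch points, as in [CDF].

**Lemma 3.4.** *We have $\mathcal U(\mu)=\bigcup_\alpha\mathcal G(\mu-2\alpha)$, where $\alpha$ ranges over the integer vectors with $0\le2\alpha_i\le n_i$.*

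*Proof.* If $u\notin\mathcal G(\mu)$, then $n_i\ge c_x+\sum_{j\in I_x\setminus\{i\}}n_j+2$ for some $x$ and some $i\in I_x$. Hence $u\in\mathcal U(\mu-2e_i)$, and we conclude by induction on $\sum n_i$. ∎

## 4. Connectedness theorems

In this section we state the two forms of positivity that we need. The first is the case of zero loci in the theorem of Fulton and Lazarsfeld [FL] (see also [La, Theorem 7.2.1]).

**Theorem 4.1.** *On an irreducible projective variety of dimension $n$, the common zero set of sections of $r<n$ ample line bundles is non-empty and connected.*

The second is a relative form of Grothendieck's local connectedness theorem [Gr, Exposé XIII, Théorème 2.1]. We use that theorem as follows: in a normal analytic germ of dimension $n$, the common zero set of at most $n-2$ functions vanishing at the origin stays connected after the origin is removed.

**Lemma 4.2.** *Let $\pi\colon Y\to\mathcal X$ be a proper map from an irreducible complex space. Let $N\subset Y$ be a closed analytic subset which, locally over $\mathcal X$, is the common zero set of $r$ sections of a line bundle $H$ that is ample on the fibers.*

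1. *The set $N$ meets every irreducible closed analytic subset of dimension at least $3g-2+r$.*
2. *If $\dim Y\ge 3g-1+r$, then $N$ is non-empty and connected.*

*Proof.* A subset as in (1) has a fiber of dimension at least $r$. Such a fiber meets any $r$ ample divisors.

For (2) we may replace $Y$ by its normalization. Let $Y\to\Sigma\to\mathcal X$ be the Stein factorization and fix $s\in\Sigma$. Over a neighborhood of $s$, contract the zero section of $H^{-1}$ onto $\Sigma$. The resulting relative cone is normal of dimension $\dim Y+1$.

Near its vertex over $s$, the cone over $N\cap Y_s$ is cut out by $3g-2+r$ functions, namely the $r$ sections and local coordinates on $\mathcal X$. Since $3g-2+r\le(\dim Y+1)-2$, Grothendieck's theorem shows that $N\cap Y_s$ is connected. It is non-empty because $\dim Y_s\geq r$. Thus $N\to\Sigma$ is proper and surjective with connected fibers, and $\Sigma$ is connected. ∎

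## 5. Adjacency of the strata

In this section we show that $\pi_0$ changes neither when we pass from $\mathcal G(\mu)$ to $\mathcal U(\mu)$ nor when we add a branch point of order two. Throughout, all entries of $\mu$ are positive.

We use the following observation twice. Let $F$ and $G$ be closed analytic subsets of a complex space.

> $(*)$ If each connected component of $G$ meets $F$ in a non-empty connected set, then $\pi_0F\to\pi_0(F\cup G)$ is bijective.

Indeed, every locally constant function on $F$ then extends uniquely to one on $F\cup G$.

### 5.1. Intersections of the pieces

Write $\mathcal G_\alpha=\mathcal G(\mu-2\alpha)$. Choose a total order $\prec$ on the indices $\alpha$ that extends the componentwise order, and set
$$\mathcal E_\alpha=\mathcal G_\alpha\cap\bigcup_{\beta\prec\alpha}\mathcal G_\beta .$$
When $\alpha$ is fixed, we write $\mu'=\mu-2\alpha$ and $n_i'=n_i-2\alpha_i$.

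**Lemma 5.1.** *A point of $\mathcal G_\alpha$ lies in $\mathcal E_\alpha$ if and only if one of the following holds:*

- *(a) $p_i=p_j$ for some $i\ne j$ with $\alpha_i,\alpha_j>0$;*
- *(b) the point lies in $\mathcal G_{\alpha-e_i}$ for some $i$ with $\alpha_i>0$.*

*Moreover, $\mathcal E_\alpha$ is a union of irreducible closed analytic sets of dimension $k-1$.*

*Proof.* Raising two entries of a balanced tuple by $2$ keeps it balanced. So a point of type (a) lies in $\mathcal G_{\alpha-e_i-e_j}$, and both types lie in $\mathcal E_\alpha$.

For $i\in I_x$ with $\alpha_i>0$, a point of $\mathcal G_\alpha$ lies in $\mathcal G_{\alpha-e_i}$ exactly when
$$n_i'+2\le c_x+\sum_{j\in I_x\setminus\{i\}}n_j'. \tag{5.1}$$
Let $u\in\mathcal G_\alpha\cap\mathcal G_\beta$ with $\beta\prec\alpha$. Choose $i$ with $\beta_i<\alpha_i$ and put $x=p_i$. If (a) fails, then $\alpha_j=0$ for all $j\in I_x\setminus\{i\}$. Hence
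$$n_i'+2\le n_i-2\beta_i\le c_x+\sum_{j\in I_x\setminus\{i\}}(n_j-2\beta_j)\le c_x+\sum_{j\in I_x\setminus\{i\}}n'_j,$$
and (b) holds.

We turn to dimensions. The loci of type (a) are hypersurfaces in $\mathcal G_\alpha$, which has pure dimension $k$ by Proposition 3.3.

Suppose $u$ satisfies (5.1). Since $c_x\le\sum_{I_x}n_j'$, there is an index $j\in I_x\setminus\{i\}$ with $n_j'\ge1$. Put
$$m=c_x+\sum_{l\in I_x\setminus\{i,j\}}n_l',\qquad c'=\min(n_i'+n_j',\,m).$$
Let $\nu$ be obtained from $\mu'$ by replacing the two entries $n_i',n_j'$ by the single entry $c'$. By Lemma 3.1, the triple $(c',n_i',n_j')$ is balanced and $u$ defines a point of $\mathcal G(\nu)$.

The triple $(c',n_i'+2,n_j')$ is also balanced. The only inequality to check is $n_i'+2\le c'+n_j'$. It follows from (5.1) if $c'=m$, and from $n_j'\ge1$ if $c'=n_i'+n_j'$.

Now place both $p_i$ and $p_j$ at the marked point of order $c'$. This gives a proper injective holomorphic map $\mathcal G(\nu)\to\mathcal U(\mu)$ whose image contains $u$. By the converse part of Lemma 3.1, the image lies in $\mathcal G_\alpha\cap\mathcal G_{\alpha-e_i}$. It has pure dimension $k-1$ by Proposition 3.3. ∎

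### 5.2. Attaching the extra components

**Proposition 5.2.** *If $k\ge3g$, then $\pi_0\,\mathcal G(\mu)\to\pi_0\,\mathcal U(\mu)$ is bijective.*

*Proof.* We add the pieces of Lemma 3.4 in the order $\prec$, starting with $\mathcal G_0=\mathcal G(\mu)$. By $(*)$, it suffices to show that $C\cap\mathcal E_\alpha$ is non-empty and connected for every $\alpha\ne0$ and every component $C$ of $\mathcal G_\alpha$.

Let $J=\{j:n_j'=0\}$. Note that $\alpha_j>0$ for all $j\in J$. Choose $i\in J$ if $J\neq\emptyset$, and otherwise choose any $i$ with $\alpha_i>0$. We regard $C$ as a subset of $\mathcal U(\mu')$, so that $\operatorname{div}W(\varphi)=\sum n_j'p_j$, and we map it to $\mathcal X$ by $(X,p_i)$.

On $C\cap\mathcal M_\rho(\mu')$, the value of the developing map at $p_i$ is a point $v$ in the fiber of $\mathcal P$ over $p_i$. Let $Y\subset C\times_{\mathcal X}\mathcal P$ be the closure of the graph of $v$. It is an irreducible component of the analytic set $\{\varphi(p_i)\in v\}$. It has dimension $k$, maps onto $C$, and is proper over $\mathcal X$.

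Represent $v$ by a constant vector in an adapted frame. The function $\det(\varphi,v)$ vanishes at $p_i$ to order at least $n_i'+1$. This holds on the graph, and hence on all of $Y$. Its Taylor coefficient of order $n_i'+1$ is thus a section of a line bundle on $Y$. Let $N\subset Y$ be the union of the zero set of this section and the divisors $\{p_j=p_i\}$ for $j\in J\setminus\{i\}$.

The fiber of $Y$ over $(X,p_i)$ is finite over
$$\mathcal Q\big(\textstyle\sum n_j'\big)_X\times\mathbb P^1\times X^{J\setminus\{i\}},$$
because the points $p_l$ with $n_l'>0$ are zeros of $W(\varphi)$. On this fiber, the line bundle defining $N$ is the pullback of
$$H_{p_i}\boxtimes\mathcal O_{\mathbb P^1}(1)\boxtimes\mathcal O_X(p_i)^{\boxtimes(J\setminus\{i\})}.$$
It is therefore ample by Lemma 2.1. Since $k\ge3g$, Lemma 4.2 with $r=1$ shows that $N$ is non-empty and connected.

Next we check that the image $\overline N\subset C$ of $N$ lies in $\mathcal E_\alpha$. Points with $p_j=p_i$ and $j\in J\setminus\{i\}$ are of type (a). At any other point of $N$, put $x=p_i$ and let $a$ be the vanishing order of $\varphi$ at $x$. Then $2a+c_x=\sum_{I_x}n_j'$. The vanishing order of $\det(\varphi,v)$ is either $a$ or $a+c_x+1$, and by assumption it is at least $n_i'+2$. Thus $a+c_x\ge n_i'+1$. Multiplying by two gives (5.1), so the point is of type (b).

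By Lemma 5.1, the set $C\cap\mathcal E_\alpha$ is a union of irreducible sets of dimension $k-1\ge3g-1$. The preimage in $Y$ of each of them has a component of at least this dimension, which meets $N$ by Lemma 4.2(1). So each of these sets meets the connected subset $\overline N$ of $C\cap\mathcal E_\alpha$. This proves the proposition. ∎

### 5.3. Adding a branch point of order two

**Proposition 5.3.** *If $k\ge3g$, there is a bijection $\pi_0\,\mathcal U(\mu)\to\pi_0\,\mathcal U(\mu,2)$ that preserves $\theta$.*

*Proof.* The space $\mathcal U(\mu,0)=\mathcal U(\mu)\times_{\mathcal T}\mathcal X$ has the same components as $\mathcal U(\mu)$. Its inclusion in $\mathcal U(\mu,2)$ preserves $\theta$, and its image is
$$N=\{\varphi(p_{k+1})=0\}.$$
Here $\varphi$ is the section attached to a point of $\mathcal U(\mu,2)$.

Map $\mathcal U(\mu,2)$ to $\mathcal X$ by $(X,p_{k+1})$. All entries of $(\mu,2)$ are positive, so $\mathcal U(\mu,2)$ is finite over $\mathcal Q(b+2)$. By Lemma 2.1, the set $N$ is locally over $\mathcal X$ the zero set of two sections of a line bundle that is ample on the fibers.

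By Lemma 3.4, the space $\mathcal U(\mu,2)$ is the union of $N$ and the pieces $\mathcal G(\mu-2\alpha,2)$. Order the indices for $(\mu,2)$ so that those with last coordinate zero come first. Starting from $N$, add the corresponding pieces in this order.

Let $C$ be a component of the piece being added. It is irreducible of dimension $k+1\ge3g+1$, so $C\cap N$ is non-empty and connected by Lemma 4.2(2). By Lemma 5.1, the intersection of $C$ with the earlier pieces is a possibly empty union of irreducible sets of dimension $k\ge3g$. Each of these meets $N$ by Lemma 4.2(1). Hence $C$ meets the part already constructed in a non-empty connected set, and $(*)$ applies. ∎

## 6. Classification of the components

In this section we compute $\pi_0\,\mathcal U(\mu)$ for large $k$ and deduce the main theorems. The next proof uses a join, in the manner of the connectedness theorem of Fulton and Hansen [FH].

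**Proposition 6.1.** *If all $n_i$ are positive and $k\ge4g-2$, then $\theta\colon\pi_0\,\mathcal U(\mu)\to\Theta(\mu)$ is bijective.*

*Proof.* The space $\mathcal U(\mu)$ is proper over the connected base $\mathcal T$. It therefore suffices to show that, for each $X$, every fiber of $\theta$ on $\mathcal U(\mu)_X$ is non-empty and connected.

Consider
$$\Pi=\Big\{(p,\Lambda)\in X^k\times\mathrm{Pic}:\ K_X\otimes\det E\otimes\Lambda^2\cong\mathcal O\big(\textstyle\sum n_ip_i\big)\Big\}.$$
This is an unramified cover of $X^k$ of degree $2^{2g}$. Moving $p_i$ around a loop $\gamma$ changes $\Lambda$ by the two-torsion point $n_i[\gamma]\in H_1(X,\mathbb Z/2)$. Thus $\Pi$ is connected if some $n_i$ is odd. Otherwise it is a union of copies of $X^k$, one for each theta characteristic. In both cases its components are indexed by $\Theta(\mu)$. Fix one of them, $\Pi_0$.

Since $b>2g-2$, the spaces $H^0(K_X\otimes\det E\otimes\Lambda^2)$ form a vector bundle $R$ on $\mathrm{Pic}$, which we construct using $\mathcal L^2$. It is the pullback of a normalized Picard bundle under a finite map, so $R^*$ is ample. Hence $\mathcal O(1)$ is ample on
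$$P=\mathbb P(\operatorname{Sym}^2V\oplus R).$$

For $(p,\Lambda)\in \Pi_0$, let $\ell_p\subset R_\Lambda$ be the line of sections vanishing on $\sum n_ip_i$. Define
$$Y=\big\{(p,\Lambda,[\varphi^2,\omega]):\ \varphi\in V_\Lambda,\ \omega\in\ell_p,\ (\varphi,\omega)\ne(0,0)\big\}\subset \Pi_0\times_{\mathrm{Pic}}P.$$
This is a bundle of weighted projective spaces over $\Pi_0$. It is irreducible of dimension $k+\operatorname{rk}V$. The map $Y\to P$ is generically finite, because a non-zero $\omega$ determines $p$ up to finitely many choices.

Choose distinct points $x_0,\dots,x_b$ outside $Z$, and impose the following equations on $P$:

- the squares of the $2\deg Z$ polar coefficients of $\varphi$ vanish;
- $W(\varphi)(x_j)=\omega(x_j)$ for $j=0,\dots,b$.

Each equation is linear in $(\varphi^2,\omega)$, and is given by a section of an ample line bundle $\mathcal O(1)\otimes\mathcal L_x^2$. By (2.2), the dimension of $Y$ exceeds the number of equations by
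$$(k+b+4-4g+2\deg Z)-(2\deg Z+b+1)=k+3-4g\ge1.$$
Let $Y\to Y'\to P$ be the Stein factorization. Theorem 4.1 shows that the solution set in $Y'$ is non-empty and connected. The fibers of $Y\to Y'$ are connected, so the same holds in $Y$.

At a solution, $\varphi$ is holomorphic. Then $W(\varphi)-\omega$ is a section of a line bundle of degree $b$ with $b+1$ zeros, so $W(\varphi)=\omega$. It follows that $\varphi\ne0$, and then $\omega\ne0$ because $\rho$ is irreducible. The solution set therefore maps continuously onto the part of $\mathcal U(\mu)_X$ lying over $\Pi_0$. This part is consequently non-empty and connected. ∎

*Proof of Theorem 1.1.* Choose $m\ge0$ with $k+m\ge4g-2$, and let $(\mu,2^m)$ denote $\mu$ followed by $m$ entries equal to $2$. Propositions 3.3, 5.2, 5.3 and 6.1 give bijections
$$\pi_0\,\mathcal M_\rho(\mu)\;\cong\;\pi_0\,\mathcal G(\mu)\;\cong\;\pi_0\,\mathcal U(\mu)\;\cong\;\pi_0\,\mathcal U(\mu,2^m)\;\cong\;\Theta(\mu,2^m)=\Theta(\mu).$$
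Their composition is induced by $\theta$. ∎

*Proof of Theorem 1.2.* The fiber $\mathcal Q(b)_X$ is cut out by $2\deg Z$ ample equations in $\mathbb P(V)$, which has dimension $b+3-3g+2\deg Z$. For $b\ge3g-2$ it is non-empty and connected by Theorem 4.1 (compare the treatment of line subbundles in [La, §7.2]). By properness, $\mathcal Q(b)$ is connected.

For $\mu=(1^b)$, every tuple $(c_x,1,\dots,1)$ that occurs is balanced, so $\mathcal G(1^b)=\mathcal U(1^b)$. The map $\mathcal U(1^b)\to\mathcal Q(b)$ is finite and surjective, and its fibers are the orbits of the symmetric group. This group therefore permutes the components of $\mathcal G(1^b)$ transitively. By Proposition 3.3, the image of $\mathcal M_\rho(1^b)$ is connected and dense in $\mathcal Q(b)$. It is contained in $\mathcal M_{b,\rho}$, which proves the theorem. ∎

**Remark 6.2.** The following example is given in [CDF] for $k=2$. For $2\le k\le2g-3$, there is a hyperbolic metric on $S$ with $k$ cone points of angle $4\pi$ [Tr]. Its holonomy $\rho$ has non-zero Euler class and is therefore non-elementary. Its developing map takes values in the upper half-plane. This property is open by the compactness of $S$, and closed by the open mapping theorem.

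On the other hand, take a structure with holonomy $\rho$ and $w(\rho)$ branch points [GKM], and insert functions of type $(0;1,1)$ at unbranched points. This produces a point of $\mathcal M_\rho(1^k)$ whose developing map is surjective. Hence $\mathcal M_\rho(1^k)$ and $\mathcal M_{k,\rho}$ are both disconnected.
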